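\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm (\roman{enumi})}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bx}{box}

\title[Convergence exponents of oscillatory integrals]
{Convergence exponents and moments of oscillatory integrals with
polynomial or subanalytic phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

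\begin{document}

\begin{abstract}
We study the $L^p$-norms, in the frequency variable, of oscillatory
integrals with globally subanalytic phase and constructible amplitude.
These include the singular integral of any system of real polynomials.
The first theorem shows that the convergence exponent is rational or
infinite, that there is divergence at the exponent, and that the
distribution function obeys an asymptotic formula. The second gives an
asymptotic formula for the moments of every real order $p>0$. By the third,
systems of $N$ polynomials of bounded degree have finitely many exponents
$\gamma$, and $\max(\gamma,N)$ can be computed by an algorithm.
\end{abstract}

\maketitle

\section{Introduction}

To a system $P=(P_1,\ldots,P_N)$ of real polynomials in $n$ variables one
attaches the oscillatory integral and the singular integral
\[
I_P(\xi)=\int_{[0,1]^n}e^{i\xi\cdot P(y)}\,dy,
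\qquad
\int_{\RR^N}|I_P(\xi)|^p\,d\xi .
\]
The infimum of the $p>0$ for which the latter is finite is called the
convergence exponent of $P$. It enters the circle method through the
leading constant in mean value theorems, and it limits the range of the
Fourier extension estimates for the manifold parameterized by $P$. Hua
\cite{Hua} asked for its value when $P=(y,y^2,\ldots,y^k)$. Arkhipov,
Karatsuba and Chubarikov \cite{AKC} found this value and raised the problem
in several variables. Since then the exponent has been determined for one
family of systems at a time, by estimates made for that family.

For a general system even the qualitative questions have, to our knowledge,
remained open. Is the exponent rational? Can the singular integral converge
at the exponent? When it diverges, do its truncations have an asymptotic
formula? Can the exponent be found by a finite procedure? The classical
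expansions of $I_P$ along rays do not settle these questions, because they
are not uniform in the direction. Moreover, $|I_P|^p$ can be rewritten as an
oscillatory integral by expanding the power only when $p$ is an even
integer.

In this paper we answer the first three questions for all systems, and more
generally for all subanalytic phases. We answer the fourth whenever the
exponent is at least $N$, as it is in Tarry's problem. Below $N$ we give no
algorithm, and we show that any such algorithm would decide equalities
between periods. Our results concern the nature of the exponent; we do not
obtain closed formulas for particular systems.

\subsection{The Main Results}\label{s:results}

Throughout, a set or function is called \textbf{subanalytic} if it is
globally subanalytic, that is, definable in the real field with restricted
analytic functions. A function is \textbf{constructible} if it is a finite
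sum of finite products of subanalytic functions and logarithms of positive
subanalytic functions.

Fix $N\geq1$, a bounded subanalytic set $X\subset\RR^m$, a subanalytic map
$\phi:X\times\RR^n\to\RR^N$, and a constructible function
$f:X\times\RR^n\to\RR$ with $\sup_{x\in X}\int|f(x,y)|\,dy<\infty$. Put
\begin{equation}\label{eq:I}
I(x,\xi)=\int_{\RR^n}f(x,y)\,e^{i\xi\cdot\phi(x,y)}\,dy,
\qquad (x,\xi)\in Z:=X\times\RR^N .
\end{equation}
Integrals and volumes on $Z$ refer to Lebesgue measure. We allow $m=0$, in
which case $X$ is a point of mass one. This case contains $I_P$, as well as
the Fourier transforms of bounded subanalytic sets and of the surface
measures of compact real analytic submanifolds. The case $N=1$ contains the
families of integrals that describe waves near caustics.

\begin{theorem}[Convergence exponent]\label{thm:exponent}
There is $\gamma\in\QQ_{\geq0}\cup\{\infty\}$ such that, for all real $p>0$,
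\[
\int_Z|I|^p<\infty\quad\text{if and only if}\quad p>\gamma .
\]
If $0<\gamma<\infty$, then there are a rational number $b\geq0$ and
constants $c_1,c_2>0$ such that, as $R\to\infty$ and $\eps\to0^+$,
\[
\int_{|\xi|\leq R}|I|^\gamma\sim c_1(\log R)^{b+1},
\qquad
\vol\{|I|>\eps\}\sim c_2\,\eps^{-\gamma}|\log\eps|^{b}.
\]
\end{theorem}

In particular, $I$ belongs to weak $L^\gamma$ exactly when $b=0$. We deduce
Theorem \ref{thm:exponent} from a description of all the moments of $I$.

\begin{definition}
Call $I$ \textbf{negligible} if $\int_{R\leq|\xi|\leq2R}|I|=O(R^{-k})$ as
$R\to\infty$, for every $k$.
\end{definition}

If $I$ is negligible then $\gamma=0$. This never happens for $I_P$; see
Lemma \ref{lem:lower}.

\begin{theorem}[Moments]\label{thm:moments}
Suppose that $I$ is not negligible. For each real $p>0$ there are
$a(p)\in\RR$, $b(p)\in\NN+\frac p2\NN$ and $c(p)>0$ such that, for every
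$\theta>1$,
\[
\int_{R\leq|\xi|\leq\theta R}|I|^p
\ \sim\
c(p)\,(\log R)^{b(p)}\int_R^{\theta R}r^{a(p)}\,\frac{dr}{r}
\qquad(R\to\infty).
\]
On each half-line $[p_0,\infty)$ with $p_0>0$, the function $a$ is the
maximum of finitely many nonincreasing affine functions with rational
coefficients.
\end{theorem}

Here $\NN=\{0,1,2,\ldots\}$. Some averaging over the radius is necessary, as
the Fourier transform of a ball vanishes on arbitrarily large spheres. On
individual spheres we obtain the optimal upper bound, in the following
form.

\begin{corollary}[Spherical averages]\label{cor:sphere}
Suppose that $I$ is not negligible, and let $p>0$. For large $R$,
\[
\int_X\int_{S^{N-1}}\sup_{R\leq r\leq2R}|I(x,r\omega)|^p\,d\omega\,dx
\ \asymp\ R^{a(p)-N}(\log R)^{b(p)} .
\]
\end{corollary}

The last theorem concerns the dependence of the exponent $\gamma(P)$ of
$I_P$ on the system $P$.

\begin{theorem}[Polynomial systems]\label{thm:poly}
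Consider systems $P$ of $N$ real polynomials in $n$ variables of degree at
most $k$.
\begin{enumerate}
\item For fixed $n,N,k$, the exponent $\gamma(P)$ takes finitely many
values.
\item For fixed $n,N,k$, each level set of $P\mapsto\max(\gamma(P),N)$ is a
semialgebraic set of coefficients, defined over $\QQ$.
\item There is an algorithm that computes $\max(\gamma(P),N)$ from any
system $P$ with rational coefficients.
\end{enumerate}
\end{theorem}

\subsection{Some context}

Let $P$ consist of all monomials in $n$ variables of degrees $1$ to $k$,
with $k\geq2$. This is the system of Tarry's problem. Its exponent is
$k(k+1)/2+1$ for $n=1$ by \cite{AKC}, it is $2(n+1)$ for $k=2$ by
Mockenhaupt \cite{Mock}, and it is $k(k+1)(k+2)/6+2$ for $n=2$ by Basu, Guo,
Zhang and Zorin-Kranich \cite{BGZZ}. Ikromov \cite{Ikr} proved the lower
bound $\binom{n+k}{n+1}+1$, which exceeds $N$. Other systems of monomials
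are treated in \cite{ACK} and \cite{Cha}. The behavior at the exponent is a
delicate point: as explained in \cite{BGZZ}, for $n=2$ and $k=3$ convergence
had been claimed at $p=12$, where the integral in fact diverges.

The method of \cite{BGZZ} bounds $|I_P(\xi)|$ by the largest volume of a set
on which $\xi\cdot P$ varies by at most one. That paper also announces that
the convergence exponent of this bound is $\max(\gamma(P),N)$. We use this
fact for Theorem \ref{thm:poly}, and include its short proof. The bound is
never smaller than a constant times $1/|\xi|$ at infinity, so a finer one is
needed for Theorems \ref{thm:exponent} and \ref{thm:moments}.

Sharp orders of magnitude for $L^p$-averages over spheres were found for
measures on curves by Brandolini, Gigante, Greenleaf, Iosevich, Seeger and
Travaglini \cite{BGGIST}. For $N=1$, the growth rates of the moments over the
parameter $x$ were introduced in optics by Berry \cite{Berry}, who derived
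them for the elementary catastrophes by scaling arguments. In the generality
of \eqref{eq:I}, Cluckers and Miller \cite{CM16} proved power decay under a
hyperplane condition, and Cluckers, Comte, Miller, Rolin and Servi
\cite{CCMRS} placed $I$ in an algebra of functions that is stable under
integration. This algebra contains $|I|^p$ for even $p$. For constructible
functions, which do not oscillate, the rationality of critical exponents is
proved in \cite{CM13}.

The maximum with $N$ cannot be dropped from Theorem \ref{thm:poly}(ii), as
we now show.

\begin{example}\label{ex:period}
Let $N=1$, $n=4$, and for $\sigma,\tau>0$ let
\[
P=y_1(1-y_1)(1-2y_1)\,\bigl((1-y_1)(1+\sigma y_2)+\tau y_1\bigr)\,
(1+y_3)(1+y_4).
\]
Take a smooth partition of unity in $y_1$. Near $y_1=0,\frac12,1$ we have
$\partial P/\partial y_1\neq0$, and we integrate by parts twice in $y_1$.
Away from these points $P$ has no zeros, and integration in $y_3$ and $y_4$
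gives $O(\xi^{-2})$. Hence
\[
I_P(\xi)=\frac{(\log2)^2}{i\xi}
\left(\frac1\tau-\frac{\log(1+\sigma)}{\sigma}\right)+O(\xi^{-2}).
\]
Thus $\gamma(P)\leq\frac12$ on the transcendental curve
$\tau=\sigma/\log(1+\sigma)$, and $\gamma(P)=1$ off it.
\end{example}

One may replace $1+\sigma y_2$ and $\tau$ by any polynomials $g_0,g_1$ in
further variables that are positive on the closed unit cube. So an algorithm
for $\gamma(P)$ itself would decide whether the integrals of $1/g_0$ and
$1/g_1$ over the cube agree. This is an instance of the equality problem for
periods of Kontsevich and Zagier \cite{KZ}.

\subsection{Our Method}

We average $|I(x,t\xi)|^2$ over $t>0$ against the weight $t^{K-1}e^{-t}$,
with $K$ large. The result $G(x,\xi)$, which we call the envelope of $I$, is
constructible by the integration theorem of \cite{CM11}. The key estimate,
Proposition \ref{prop:envelope}, bounds $|I|^2$ pointwise by a constant times
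$G$. Its proof adapts the monotonicity argument of \cite{BGZZ} to a positive
definite function. The estimate amounts to a reverse H\"older inequality
along rays, and therefore $|I|$ and $G^{1/2}$ have moments of the same size.

To pass from sizes to asymptotic formulas, we show that every continuous
statistic of $t\mapsto|I(x,t\xi)|^2/G(x,\xi)$ is a uniform limit of functions
definable in an o-minimal structure. It thus has limits along definable
curves, although $I$ itself oscillates. In Section \ref{s:powers} we
integrate such functions against real powers of $G$, using
rectilinearization and dominated convergence along suitable curves. Section
\ref{s:proofs} combines these steps. Section \ref{s:poly} treats polynomial
systems, where the algorithm comes from replacing volumes by a first-order
substitute.

\section{Subanalytic and constructible functions}\label{s:prelim}

This section fixes notation and states the results on tame functions that
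we use.

\begin{notation}
For $z=(x,\xi)\in Z$ and $t>0$, write $tz=(x,t\xi)$, so that $d(tz)=t^Ndz$.
The letter $C$ denotes a positive constant that may change from line to line.
We write $C_c$ for the space of continuous real functions with compact
support in $(0,\infty)$. A function is analytic on a compact set if it is
analytic on a neighborhood of it. \textbf{Definable} means definable with
real parameters in $\RR_{\mathrm{an},\exp}$, the real field with restricted
analytic functions and the exponential function.
\end{notation}

Constructible functions are definable, and $\RR_{\mathrm{an},\exp}$ is
o-minimal \cite{DMM}. We need the following standard consequence \cite{vdD}.
If $V(z,\sigma)$ is definable, with $\sigma\in\RR$, then there is $M$ such
that for each $z$ the line is a union of at most $M$ points and intervals on
which $V(z,\cdot)$ is monotone. In particular, a bounded definable function
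of one variable has a limit at $+\infty$.

\begin{theorem}[{\cite[Theorem 1.3]{CM11}}]\label{thm:int}
Let $Y$ be subanalytic and let $g$ be constructible on $Y\times\RR^n$. If
$g(z,\cdot)$ is integrable for every $z\in Y$, then
$z\mapsto\int g(z,y)\,dy$ is constructible on $Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{CM13}}]\label{thm:classes}
Let $Y$ be subanalytic and let $g$ be constructible on $Y\times\RR^N$. As $z$
runs over $Y$, only finitely many sets
$\{q>0:g(z,\cdot)\in L^q(\RR^N)\}$ occur.
\end{theorem}

The next statement is the case without parameters of
\cite[Theorem 1.5]{CM13}, after the power substitution described there.

\begin{theorem}[Rectilinearization]\label{thm:rect}
Let finitely many subanalytic functions be given on a subanalytic set
$D\subset\RR^e$. Up to a null set, $D$ is a finite disjoint union of images
of subanalytic analytic isomorphisms $F$, called charts, with the following
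properties. The domain of $F$ is $U\times(0,1)^d$, where $U\subset\RR^{e-d}$
is bounded, open and connected. In the coordinates $(u,\zeta)$ on this
domain, the Jacobian determinant of $F$ and the pullback of each given
function are either zero or of the form $\zeta^r\,\omega(u,\zeta)$, where
$r\in\ZZ^d$ and $\omega$ is analytic and nowhere zero on
$\overline U\times[0,1]^d$.
\end{theorem}

\begin{definition}
A real function on a definable set is \textbf{regular} if it is a uniform
limit of bounded definable functions.
\end{definition}

Regular functions are bounded and measurable, and they are stable under sums,
products, and pullback by definable maps. If $h$ is regular and $r\mapsto
z(r)$ is a definable curve, then $h(z(r))$ has a limit as $r\to\infty$.

\section{The envelope of an oscillatory integral}\label{s:envelope}

In this section $X$ need not be bounded. Fix an integer $K\geq2$ and put
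$w(t)=t^Ke^{-t}$.

\begin{definition}
The \textbf{envelope} of $I$, of order $K$, is the bounded function
\[
G(z)=\int_0^\infty|I(tz)|^2\,w(t)\,\frac{dt}{t},\qquad z\in Z.
\]
\end{definition}

\begin{lemma}\label{lem:constr}
For integers $k\geq0$ and $j,l\geq1$, the real and imaginary parts of
\[
(z,\sigma)\longmapsto
\int_0^\infty|I(tz)|^{2k}\,t^je^{-(l+i\sigma)t}\,\frac{dt}{t}
\]
are constructible on $Z\times\RR$. In particular, $G$ is constructible.
\end{lemma}

\begin{proof}
For $y=(y_1,\ldots,y_{2k})\in(\RR^n)^{2k}$, put
\[
F(x,y)=\prod_{r=1}^{2k}f(x,y_r),\qquad
\Phi(z,y)=\sum_{r=1}^{2k}(-1)^r\,\xi\cdot\phi(x,y_r).
\]
Then $|I(tz)|^{2k}=\int Fe^{it\Phi}dy$. By Fubini's theorem the function in
question is
\[
(j-1)!\int\frac{F(x,y)}{(l+i\sigma-i\Phi(z,y))^{j}}\,dy .
\]
The integrand has constructible real and imaginary parts and is bounded by
$|F|$. Now apply Theorem \ref{thm:int}.
\end{proof}

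\begin{proposition}\label{prop:envelope}
There is a constant $C_0$ such that
\[
w(t)\,|I(tz)|^2\leq C_0\,G(z)\qquad\text{for all $z\in Z$ and $t>0$.}
\]
\end{proposition}

\begin{proof}
Put $g_z(t)=w(t)|I(tz)|^2$ and
\[
V(z,\sigma)=\int_0^\infty g_z(t)\cos(\sigma t)\,\frac{dt}{t}.
\]
The function $V$ is smooth in $\sigma$, and $|V(z,\sigma)|\leq G(z)$ because
$g_z\geq0$. It is definable by Lemma \ref{lem:constr}, so $V(z,\cdot)$ has at
most $M$ intervals of monotonicity, with $M$ independent of $z$. Therefore
\[
\int_\RR|\partial_\sigma V(z,\sigma)|\,d\sigma\leq2M\,G(z).
\]
Now $-\partial_\sigma V=\int_0^\infty g_z(t)\sin(\sigma t)\,dt$, and the odd
extension of $g_z$ is continuous and integrable. Fourier inversion gives
\[
g_z(t)=-\frac1\pi\int_\RR\partial_\sigma V(z,\sigma)\sin(\sigma t)\,d\sigma
\leq\frac{2M}{\pi}\,G(z).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:reverse}
For each $q>0$ there is $C$ such that, for all $z\in Z$,
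\[
C^{-1}|I(z)|^{2q}\ \leq\ G(z)^q\ \leq\
C\int_0^\infty|I(tz)|^{2q}\,w(t)^{q/2}\,\frac{dt}{t}.
\]
If $p>4N/K$, then $I\in L^p(Z)$ if and only if $G\in L^{p/2}(Z)$.
\end{corollary}

\begin{proof}
The first inequality is Proposition \ref{prop:envelope} with $t=1$. For
$q\leq1$, the proposition gives
\[
G(z)\leq(C_0G(z))^{1-q}\int_0^\infty|I(tz)|^{2q}\,w(t)^q\,\frac{dt}{t},
\]
and the second inequality follows since $w$ is bounded. For $q>1$ it is
H\"older's inequality, applied to the factors $|I(tz)|^2w^{1/2}$ and
$w^{1/2}$. For the last assertion, integrate over $Z$ with $q=p/2$, and note
that $\int_0^\infty t^{-N}w(t)^{p/4}\,dt/t$ is finite.
\end{proof}

If $G(z)=0$, then $I(tz)=0$ for all $t>0$. At such points we give quotients
by $G(z)$ the value $0$.

\begin{lemma}\label{lem:regular}
Let $\Psi(v,t)$ be continuous on $[0,\infty)\times(0,\infty)$ and zero for
$t$ outside a compact subset of $(0,\infty)$. Then
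\[
h(z)=\int_0^\infty\Psi\left(\frac{|I(tz)|^2}{G(z)},\,t\right)dt
\]
is a regular function on $Z$.
\end{lemma}

\begin{proof}
On the definable set $\{G=0\}$ the function $h$ is constant, so we work on
$\{G>0\}$. By Proposition \ref{prop:envelope}, the quantity
$g(z,t)=w(t)|I(tz)|^2/G(z)$ lies in $[0,C_0]$. The formula
$H(v,e^{-t})=e^t\,\Psi(v/w(t),t)$, extended by zero, defines a continuous
function $H$ on $[0,C_0]\times[0,1]$, and
\[
h(z)=\int_0^\infty H\bigl(g(z,t),e^{-t}\bigr)\,e^{-t}\,dt .
\]
Replacing $H$ by a polynomial within $\delta$ of it changes $h$ by at most
$\delta$. The monomial with exponents $(k,l)$ contributes
\[
G(z)^{-k}\int_0^\infty|I(tz)|^{2k}\,t^{kK}e^{-(k+l+1)t}\,dt,
\]
which is at most $C_0^k$ and is definable by Lemma \ref{lem:constr}.
\end{proof}

\section{Integration of powers of constructible functions}\label{s:powers}

No oscillatory integral occurs in this section. The set $X$ is again bounded,
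and $G$ is a general constructible function.

\begin{proposition}\label{prop:powers}
Let $G:Z\to[0,\infty)$ be bounded and constructible. Suppose that there is no
$R$ such that $G$ vanishes almost everywhere on $\{|\xi|\geq R\}$. Then there
are numbers $A(q)\in\RR$ and $B(q)\in\NN+q\NN$, for $q>0$, such that
$q\mapsto A(q)$ is the maximum of finitely many nonincreasing affine
functions with rational coefficients, and such that the following hold for
each $q>0$, with $A=A(q)$ and $B=B(q)$.
\begin{enumerate}
\item For each regular $h$ on $Z$ there is a number $c[h]$ such that, for all
$\chi\in C_c$,
\[
\lim_{R\to\infty}(\log R)^{-B}\int_Z G^q\,h\,|\xi|^{-A}\chi(|\xi|/R)\,dz
=c[h]\int_0^\infty\chi(t)\,\frac{dt}{t}.
\]
Moreover, $c[1]>0$.
\item Suppose that $A(q)=0$ and that $A(q')<0$ for $q'>q$. Put
$\Lambda(\eps)=\eps^{-q}|\log\eps|^B$. Then
$\vol\{G>\eps\}=O(\Lambda(\eps))$ as $\eps\to0^+$, and
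\[
\Lambda(\eps)^{-1}\int_Zh\,\chi(G/\eps)\,dz
\]
has a finite limit for each regular $h$ and each $\chi\in C_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\{|\xi|\leq1\}$ has finite volume and affects neither assertion.

\medskip\noindent\emph{Step 1: charts.}
Apply Theorem \ref{thm:rect} on $\{|\xi|>1\}$ to $|\xi|$ and to the
subanalytic functions from which $G$ is built. Discard the charts on which
$G$ is identically zero. On each remaining chart put $\zeta_i=e^{-s_i}$, with
$s\in(0,\infty)^d$. The logarithm of $\zeta^r\omega$, for $\omega>0$, is
$-r\cdot s$ plus an analytic function. Hence
\begin{equation}\label{eq:chart}
G=e^{-\alpha\cdot s}Q,\qquad
|\xi|=e^{\nu\cdot s}\rho(u,\zeta),\qquad
dz=e^{\beta\cdot s}\omega(u,\zeta)\,du\,ds,
\end{equation}
where $\alpha,\beta,\nu\in\ZZ^d$ and $Q=\sum_\ell c_\ell(u,\zeta)s^\ell$ is a
finite sum over $\ell\in\NN^d$. The functions $c_\ell,\rho,\omega$ are
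analytic on $\overline U\times[0,1]^d$, and $\rho,\omega$ are positive there.

A sum of the form $\sum c_\ell s^\ell$ is the zero function only if all
$c_\ell$ vanish. Indeed, if $C_0(\zeta_i),\ldots,C_r(\zeta_i)$ are analytic at
$0$ and not all zero, then $\sum_jC_j(e^{-s_i})s_i^j$ is asymptotic to a
nonzero multiple of some $e^{-es_i}s_i^j$ as $s_i\to\infty$; apply this to
each variable in turn.

Let $\pi_i$ be the operation of putting $\zeta_i=0$ in the coefficients
$c_\ell$, leaving the factors $s^\ell$ unchanged. After moving the largest
possible power of each $\zeta_i$ from the $c_\ell$ into
$e^{-\alpha\cdot s}$, we have
\begin{equation}\label{eq:pi}
\pi_iQ\neq0\qquad\text{for all }i.
\end{equation}
Let $s_i\to\infty$ with the other variables fixed and generic. As $G$ is
bounded, \eqref{eq:pi} gives $\alpha_i\geq0$. As $|\xi|>1$, we have
$\nu_i\geq0$. If $\nu_i=0$, then $\beta_i<0$, since every set
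$\{|\xi|\leq R\}$ has finite volume. By hypothesis $\nu\neq0$ on some chart.
Define
\begin{equation}\label{eq:A}
A(q)=\max\frac{\beta_i-q\alpha_i}{\nu_i},
\end{equation}
where the maximum is over all charts and all $i$ with $\nu_i>0$. This function
has the required form.

\medskip\noindent\emph{Step 2: splitting $Q$.}
Fix $q$. On each chart put
\[
\kappa=q\alpha-\beta+A\nu,\qquad E=\{i:\kappa_i=0\}.
\]
Then $\kappa_i\geq0$ for all $i$, and $\nu_i>0$ for $i\in E$. For $J\subset E$
let
\[
Q_J=\Bigl(\prod_{i\in J}\pi_i\Bigr)
\Bigl(\prod_{i\in E\setminus J}(1-\pi_i)\Bigr)Q,
\qquad\text{so that}\qquad Q=\sum_{J\subset E}Q_J .
\]
When $J$ is fixed, write $s=(s_J,s')$, and split other tuples in the same way.
The function $Q_J$ is a polynomial in $s_J$ whose coefficients depend only on
$(u,s')$. From now on we omit the $J$ with $Q_J=0$. Let $k_J$ be the degree of
$Q_J$ in $s_J$, and $Q_J^*$ its homogeneous part of that degree. The
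coefficients of $Q_J$ vanish on $\zeta_i=0$ for $i\in E\setminus J$, so for
some $D$,
\begin{equation}\label{eq:QJ}
|Q_J|\leq C(1+|s_J|)^{k_J}W(s'),\qquad
W(s')=(1+|s'|)^D\prod_{i\in E\setminus J}e^{-s_i}.
\end{equation}
Note that $\kappa\cdot s=\kappa'\cdot s'$, and that
$W(s')^qe^{-\kappa'\cdot s'}$ decays exponentially in $|s'|$.

Define
\[
B(q)=\max B_J,\qquad B_J=qk_J+|J|-1,
\]
where the maximum is over all charts and all nonempty $J$. There is at least
one such $J$: on some chart $E$ contains an index $i$, and then
$\sum_{J\ni i}Q_J=\pi_iQ\neq0$.

Finally, let $D_J$ be the set of points of the chart at which
\[
\{i\in E:s_i>|s|^{1/2}\}=J .
\]
These sets are definable and disjoint. Put
\begin{equation}\label{eq:split}
\widetilde Q=\sum_{J\neq\emptyset}\one_{D_J}Q_J,
\qquad\text{so that}\qquad
Q-\widetilde Q=Q_\emptyset+\sum_{J\neq\emptyset}(1-\one_{D_J})Q_J .
\end{equation}

For $J\neq\emptyset$ and $\vartheta\in(0,\infty)^J$, consider the curve
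$s_J=r\vartheta$, $r\to\infty$, with $(u,s')$ fixed. It is definable, so any
regular function $g$ on the chart has a limit $g^*(u,s',\vartheta)$ along it.
The curve eventually lies in $D_J$, whence $\one_{D_J}^*=1$. Also
$r^{-k_J}Q_J$ tends to $Q_J^*=Q_J^*(u,s',\vartheta)$.

\medskip\noindent\emph{Step 3: proof of} (i).
By \eqref{eq:chart},
\[
G^q|\xi|^{-A}dz=|Q|^qe^{-\kappa\cdot s}\rho^{-A}\omega\,du\,ds .
\]
Fix $J\neq\emptyset$ and write $s_J=r\vartheta$, with $\vartheta$ in the
bounded simplex $\nu_J\cdot\vartheta=1$. Then
$ds_J=r^{|J|-1}dr\,d\vartheta$ for a finite measure $d\vartheta$. Put
$L=\log R$ and substitute
\[
r=L-\nu'\cdot s'+v,\qquad\text{so that}\qquad|\xi|/R=e^v\rho .
\]
On the support of $\chi(|\xi|/R)$, the variable $v$ is bounded and
$0<r\leq L+C$. For fixed $(u,s',\vartheta,v)$ we have $r/L\to1$. By
\eqref{eq:QJ} and dominated convergence, for each regular $g$,
\begin{multline}\label{eq:limit1}
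L^{-B_J}\int|Q_J|^qe^{-\kappa\cdot s}g\,\chi(|\xi|/R)\,du\,ds\\
\longrightarrow\
\int|Q_J^*|^qe^{-\kappa'\cdot s'}g^*\,du\,ds'\,d\vartheta
\cdot\int_0^\infty\chi(t)\,\frac{dt}{t}.
\end{multline}
Here we used $\int\chi(e^v\rho^*)\,dv=\int\chi(t)\,dt/t$.

The limit is zero for $g=1-\one_{D_J}$. Moreover,
$|Q_\emptyset|^qe^{-\kappa\cdot s}$ is integrable, so its integral against
$|\chi(|\xi|/R)|$ tends to zero. Thus \eqref{eq:split} gives
\[
\int|Q-\widetilde Q|^qe^{-\kappa\cdot s}\,|\chi(|\xi|/R)|\,du\,ds=o(L^B),
\]
while the same integral with $|\widetilde Q|^q$ is $O(L^B)$. As in the lemma
of Brezis and Lieb \cite{BL}, we use that for every $\delta>0$,
\[
\bigl||Q|^q-|\widetilde Q|^q\bigr|
\leq\delta|\widetilde Q|^q+C_\delta|Q-\widetilde Q|^q .
\]
It follows that in (i) we may replace $|Q|^q$ by
$|\widetilde Q|^q=\sum_{J\neq\emptyset}\one_{D_J}|Q_J|^q$. Now apply
\eqref{eq:limit1} with $g=\one_{D_J}h\rho^{-A}\omega$, and sum over the charts
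and over $J$. Only the terms with $B_J=B$ contribute. For $h=1$ each of them
is positive, since $g^*>0$ and $Q_J^*$ is continuous and not identically zero.

\medskip\noindent\emph{Step 4: proof of} (ii).
Now $\beta=q\alpha-\kappa$. For $i\in E$ we have $\alpha_i>0$: otherwise
$\alpha_i=\beta_i=0$, and \eqref{eq:A} would give $A(q')\geq0$ for all $q'$.
Put $G_J=e^{-\alpha\cdot s}Q_J$ and $L=|\log\eps|$.

Fix $J\neq\emptyset$ and write $s_J=r\vartheta$, this time with
$\alpha_J\cdot\vartheta=1$. Substitute
\[
r=L+k_J\log L-\alpha'\cdot s'+v .
\]
Then
\[
G_J/\eps=e^{-v}L^{-k_J}Q_J,\qquad
e^{\beta\cdot s}=\eps^{-q}L^{qk_J}e^{qv-\kappa'\cdot s'} .
\]
Let $\chi$ be bounded and continuous on $[0,\infty)$ and zero near $0$. Where
$\chi(|G_J|/\eps)\neq0$, the bound \eqref{eq:QJ} gives
\[
e^r\leq e^{\alpha\cdot s}\leq Ce^L(1+r)^{k_J}W(s').
\]
It follows first that $1+r\leq CL(1+|s'|)$, and then that
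\[
e^v\leq C(1+|s'|)^{k_J}W(s').
\]
On the region defined by the last inequality, the function
$(1+|s'|)^de^{qv-\kappa'\cdot s'}$ is integrable, as one sees by integrating
first in $v$. So dominated convergence gives, for each regular $g$,
\begin{multline}\label{eq:limit2}
\eps^qL^{-B_J}\int g\,\chi(|G_J|/\eps)\,dz\\
\longrightarrow\
\int g^*\omega^*\chi(e^{-v}|Q_J^*|)\,e^{qv-\kappa'\cdot s'}
\,du\,ds'\,d\vartheta\,dv .
\end{multline}

Take $\chi\geq\one_{[1,\infty)}$. With $g=1$ we find that $\{|G_J|>\eps\}$
has volume $O(\Lambda(\eps))$. With $g=1-\one_{D_J}$ we find that its part
outside $D_J$ has volume $o(\Lambda(\eps))$. Also $G_\emptyset\in L^q$, so
$\vol\{|G_\emptyset|>\eps\}=o(\eps^{-q})$. With
$\widetilde G=e^{-\alpha\cdot s}\widetilde Q$, we conclude from
\eqref{eq:split} that for each fixed $\delta>0$,
\[
\vol\{|\widetilde G|>\eps\}=O(\Lambda(\eps)),\qquad
\vol\{|G-\widetilde G|>\delta\eps\}=o(\Lambda(\eps)).
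\]
This proves the bound on $\vol\{G>\eps\}$.

Finally let $\chi\in C_c$, with support in $[2v_0,\infty)$, and let
$\delta<v_0$. Outside a set of volume $o(\Lambda(\eps))$, the difference
between $\chi(G/\eps)$ and $\chi(|\widetilde G|/\eps)$ is bounded by the
modulus of continuity of $\chi$ at $\delta$, and it vanishes unless
$|\widetilde G|>v_0\eps$. Letting $\delta\to0$, we see that in (ii) we may
replace $\chi(G/\eps)$ by
\[
\chi(|\widetilde G|/\eps)=\sum_{J\neq\emptyset}\one_{D_J}\,\chi(|G_J|/\eps).
\]
The limit now exists by \eqref{eq:limit2}.
\end{proof}

\section{Proofs of Theorems \ref{thm:exponent} and \ref{thm:moments}}
\label{s:proofs}

Put
\[
S_p(R)=\int_{R\leq|\xi|\leq2R}|I|^p,\qquad
a_*(p)=\limsup_{R\to\infty}\frac{\log S_p(R)}{\log R}\in[-\infty,N].
\]
Since $I$ is bounded, $a_*$ is nonincreasing. By H\"older's inequality,
$(a_*(p)-N)/p$ is nondecreasing. Hence $a_*(p)=-\infty$ for all $p$ if $I$ is
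negligible, and $a_*(p)$ is finite for all $p$ otherwise.

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Fix $p_0>0$ and choose $K\geq2$ with $K>4(N-a_*(p_0))/p_0$. Then
\begin{equation}\label{eq:K}
a_*(p)-N+Kp/4>0\qquad\text{for all }p\geq p_0 .
\end{equation}
Let $G$ be the envelope of order $K$. Since $|I|^2\leq CG$ and $I$ is not
negligible, Proposition \ref{prop:powers} applies to $G$. Fix $p\geq p_0$, and
put $q=p/2$, $A=A(q)$, $B=B(q)$. By part (i) of that proposition, for large
$R$,
\begin{equation}\label{eq:T}
T(R):=\int_{R\leq|\xi|\leq2R}G^q\ \asymp\ R^A(\log R)^B .
\end{equation}
In particular $a_*(p)\leq A\leq N$.

Define positive measures $\mu_R$ on $(0,\infty)$ by
\[
\mu_R(\chi)=(\log R)^{-B}\int_Z|I|^p\,|\xi|^{-A}\chi(|\xi|/R)\,dz .
\]
By \eqref{eq:T}, their masses on any compact set stay bounded as
$R\to\infty$. For $\eta\in C_c$, the function
\[
h_\eta(z)=\int_0^\infty\left(\frac{|I(tz)|^2}{G(z)}\right)^q
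t^{N-A}\eta(t)\,\frac{dt}{t}
\]
is regular by Lemma \ref{lem:regular}. Write
$(\chi*\eta)(r)=\int\chi(r/t)\eta(t)\,dt/t$. The substitution $z\mapsto
t^{-1}z$ shows that
\[
\mu_R(\chi*\eta)
=(\log R)^{-B}\int_ZG^q\,h_\eta\,|\xi|^{-A}\chi(|\xi|/R)\,dz,
\]
and this tends to $c[h_\eta]\int\chi\,dt/t$. Since $\chi*\eta=\eta*\chi$, there
is a constant $c\geq0$ with $c[h_\eta]=c\int\eta\,dt/t$ for all $\eta$. Let
$\eta$ run through an approximate identity. Then $\chi*\eta\to\chi$ uniformly,
with supports in a fixed compact set, and so
\[
\mu_R(\chi)\longrightarrow c\int_0^\infty\chi(t)\,\frac{dt}{t}
\qquad\text{for all }\chi\in C_c .
\]
The limit measure has no atoms, so the same holds for
$\chi(t)=t^A\one_{[1,\theta]}(t)$. This is the formula of the theorem, with
$a(p)=A$, $b(p)=B$ and $c(p)=c$, provided that $c>0$.

Suppose that $c=0$. Then $S_p(tR)=o(R^A(\log R)^B)$ for every fixed $t>0$.
Integrating Corollary \ref{cor:reverse} over a shell gives
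\begin{equation}\label{eq:TS}
T(R)\leq C\int_0^\infty S_p(tR)\,t^{-N}w(t)^{p/4}\,\frac{dt}{t}.
\end{equation}
We have $S_p(r)\leq Cr^A(\log(2+r))^B$ for all $r>0$. For large $r$ this comes
from \eqref{eq:T}, and for bounded $r$ from $S_p(r)\leq Cr^N$ and $A\leq N$.
Thus, for $R\geq2$,
\[
\frac{S_p(tR)}{R^A(\log R)^B}\leq C\,t^A(1+|\log t|)^B .
\]
The right side is integrable against $t^{-N}w(t)^{p/4}\,dt/t$, by \eqref{eq:K}
and $A\geq a_*(p)$. Dominated convergence in \eqref{eq:TS} now gives
$T(R)=o(R^A(\log R)^B)$, contrary to \eqref{eq:T}.

The asymptotic formula determines $a(p)$, $b(p)$ and $c(p)$, so they do not
depend on $p_0$ or $K$. The description of $a$ on $[p_0,\infty)$ follows from
that of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The lower bound follows from Theorem \ref{thm:moments} in polar coordinates.
With $G$ as above, Proposition \ref{prop:envelope} gives
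$|I(x,r\omega)|^2\leq CG(x,r'\omega)$ for all $r,r'\in[R,2R]$. Take the
supremum over $r$, raise to the power $p/2$, average over $r'$, and use
\eqref{eq:T}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
If $I$ is negligible, the theorem holds with $\gamma=0$. Otherwise sum Theorem
\ref{thm:moments} over dyadic shells. As $b(p)\geq0$, we find that $I\in L^p$
if and only if $a(p)<0$. The function $a$ is continuous and nonincreasing, so
these $p$ form an interval $(\gamma,\infty)$ with $0\leq\gamma\leq\infty$.

Assume that $0<\gamma<\infty$. Then $\gamma$ is the zero of a nonconstant
affine function with rational coefficients. So $\gamma$ is rational, and so is
$b:=b(\gamma)$. Since $a(\gamma)=0$, summation over shells gives the first
asymptotic formula, with $c_1=c(\gamma)/(b+1)$.

For the second, take $G$ as in the proof of Theorem \ref{thm:moments} with
$p_0=\gamma$, and put $q=\gamma/2$. Proposition \ref{prop:powers}(ii) applies,
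with $\Lambda(\eps)=\eps^{-q}|\log\eps|^b$. Let
$\lambda(\eps)=\vol\{|I|^2>\eps\}$. We must show that $\lambda/\Lambda$ has a
finite positive limit.

Fix $\theta>1$ and a continuous function $\chi$ on $[0,\infty)$ with
$\one_{[\theta,\infty)}\leq\chi\leq\one_{(1,\infty)}$. Fix also $\eta\in C_c$
with $\int\eta\,dt/t=1$. Put
\[
H(z,v)=\int_0^\infty\chi\left(v\,\frac{|I(tz)|^2}{G(z)}\right)
t^N\eta(t)\,\frac{dt}{t}.
\]
The substitution $z\mapsto t^{-1}z$ gives
\begin{equation}\label{eq:H}
\int_Z\chi(|I|^2/\eps)\,dz=\int_ZH\bigl(z,G(z)/\eps\bigr)\,dz .
\end{equation}
The function $H$ is bounded, and $H(\cdot,v)$ is regular by Lemma
\ref{lem:regular}. By Proposition \ref{prop:envelope}, the quotient
$|I(tz)|^2/G(z)$ is bounded on the support of $\eta$. Hence $H$ is uniformly
continuous in $v$, uniformly in $z$, and there is $v_0>0$ such that $H=0$ for
$v\leq2v_0$.

Given $\delta>0$ and $M>2v_0$, a fine partition of unity in $v$ provides
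finitely many $\chi_j\in C_c$ and points $v_j$ with
\[
\Bigl|H(z,v)-\sum_jH(z,v_j)\chi_j(v)\Bigr|
\leq\delta\,\one_{\{v>v_0\}}+C\,\one_{\{v>M\}} .
\]
By Proposition \ref{prop:powers}(ii), the upper and lower limits of
\eqref{eq:H} divided by $\Lambda(\eps)$ are finite and differ by at most
$C(\delta+M^{-q})$. So the limit exists. The left side of \eqref{eq:H} lies
between $\lambda(\theta\eps)$ and $\lambda(\eps)$, and therefore
\[
\limsup\lambda/\Lambda\leq\theta^q\liminf\lambda/\Lambda<\infty .
\]
Letting $\theta\to1$ shows that $\lambda/\Lambda$ converges. If the limit were
zero, then
\[
\int_{|\xi|\leq R}|I|^\gamma
\leq C+\int_{R^{-N/q}}^{\sup|I|^2}q\,\eps^{q-1}\lambda(\eps)\,d\eps
=o\bigl((\log R)^{b+1}\bigr),
\]
which contradicts the first asymptotic formula.
\end{proof}

\section{Proof of Theorem \ref{thm:poly}}\label{s:poly}

In this section $m=0$ and $I=I_P$. We begin with a lower bound that allows one
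order $K$ to serve for all systems.

\begin{lemma}\label{lem:lower}
Every system $P$ in $n$ variables satisfies $\gamma(P)\geq1/(n+1)$.
\end{lemma}

\begin{proof}
Suppose that $I_P\in L^p$ with $p<1/(n+1)$, and let $G$ be an envelope of order
$K>4N/p$. By Corollary \ref{cor:reverse}, there is a unit vector $\omega$ with
$\int_1^\infty G(r\omega)^{p/2}dr<\infty$. The integrand is eventually
monotone, hence $O(1/r)$. So $I_P(\pm r\omega)=O(r^{-1/p})$.

Since $1/p>n+1$, the image of Lebesgue measure on $[0,1]^n$ under
$\omega\cdot P$ has a density of class $C^n$. This density vanishes to the left
of the minimum $t_0$ of $\omega\cdot P$, so $[t_0,t_0+\eps]$ has mass
$O(\eps^{n+1})$. But $\omega\cdot P$ is Lipschitz on the cube, so this mass is
at least a positive constant times $\eps^n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}(i)]
Take $K>4N(n+1)$, and let $G_P$ be the envelope of $I_P$ of order $K$. By Lemma
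\ref{lem:constr}, with $X$ the space of coefficients, $G_P(\xi)$ is
constructible in $(P,\xi)$. By Corollary \ref{cor:reverse} and Lemma
\ref{lem:lower}, the set $\{q:G_P\in L^q\}$ determines $\gamma(P)$. Now apply
Theorem \ref{thm:classes}.
\end{proof}

For the remaining parts we need a substitute for volume to which quantifier
elimination applies. First-order approximations of volume, with additive error,
were studied by Karpinski and Macintyre \cite{KM}. Here we need an
approximation that is accurate on a logarithmic scale.

\begin{definition}
For a bounded semialgebraic set $S\subset\RR^e$, let $\bx(S)$ be the supremum
of the products $t_1\cdots t_e$ over all $t_1,\ldots,t_e>0$ such that
\[
\exists a_1\ \forall y_1\in[a_1,a_1+t_1]\ \cdots\
\exists a_e\ \forall y_e\in[a_e,a_e+t_e]:\quad(y_1,\ldots,y_e)\in S .
\]
The supremum of the empty set is taken to be $0$.
\end{definition}

\begin{lemma}\label{lem:box}
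Let $S$ run over a semialgebraic family of subsets of $[0,1]^e$, and let
$0<\delta<1$. There is a constant $C$ such that
\[
\bx(S)\leq\vol(S)\leq C\bx(S)^{1-\delta}
\]
for all members $S$ of the family.
\end{lemma}

\begin{proof}
The fibers of $S$ in the last coordinate have a bounded number of connected
components. This settles the case $e=1$. For $e>1$, let
$S_t\subset[0,1]^{e-1}$ be the set of points whose fiber contains a closed
interval of length $t$. These sets form a semialgebraic family, and
$\bx(S)=\sup_{t>0}t\bx(S_t)$. Moreover,
\[
\sup_{t>0}\,t\vol(S_t)\leq\vol(S)\leq C\int_0^1\vol(S_t)\,dt .
\]
By induction, the left side is at least $\bx(S)$, and the right side is at most
$C\int_0^1(\bx(S)/t)^{1-\delta}dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}(ii) and (iii)]
If $1,P_1,\ldots,P_N$ are linearly dependent, then $|I_P|$ is invariant under
translation along a line, so $\gamma(P)=\infty$. This condition is
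semialgebraic and decidable, and from now on we exclude it. For $t\in\RR$, put
$S_{\xi,t}=\{y\in[0,1]^n:|\xi\cdot P(y)-t|\leq1\}$, and let
\[
\Sigma(\xi)=\sup_t\vol(S_{\xi,t}),\qquad
\Sigma_0(\xi)=\sup_t\bx(S_{\xi,t}).
\]
By the exponent of a bounded function we mean the infimum of the $p$ for which
it lies in $L^p(\RR^N)$.

We first check that $\Sigma$ has exponent $\max(\gamma(P),N)$, following
\cite[Section 1]{BGZZ}. Theorem 1.1 of that paper states that
$|I_P|\leq C\Sigma$. By the pigeonhole principle
$\Sigma(\xi)\geq C^{-1}(1+|\xi|)^{-1}$, so $\Sigma\notin L^p$ for $p\leq N$.
Conversely, $\one_{[-1,1]}(s)\leq C\int_{-1}^1(1-|t|)e^{its}dt$, whence
\[
\Sigma(\xi)\leq C\int_{-1}^1|I_P(t\xi)|\,dt .
\]
For $p>N$, Minkowski's inequality now gives $\|\Sigma\|_p\leq C\|I_P\|_p$. This
proves the claim. By Lemma \ref{lem:box}, $\Sigma_0$ has the same exponent as
$\Sigma$.

Let $Y_\eps=\{\xi:\Sigma_0(\xi)>\eps\}$. For $0<\eps<1$ this set is a
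neighborhood of the origin. By linear independence, the supremum of
$|\xi\cdot P-t|$ on the cube is at least $C^{-1}|\xi|$ for every $t$. The Remez
inequality \cite{BG} says that a polynomial $F$ of degree at most $k$ satisfies
$\vol\{|F|\leq1\}\leq C(\sup|F|)^{-1/k}$ on the cube. Thus
$\Sigma(\xi)\leq C|\xi|^{-1/k}$, and $Y_\eps$ lies in a cube of side
$C\eps^{-k}$. After rescaling, Lemma \ref{lem:box} gives, for every
$\delta\in(0,1)$,
\[
\bx(Y_\eps)\leq\vol(Y_\eps)\leq C_\delta\,\eps^{-kN\delta}\bx(Y_\eps)^{1-\delta}.
\]
The function $\eps\mapsto\bx(Y_\eps)$ is positive and semialgebraic, so it is
asymptotic to $c\,\eps^{-\sigma}$ for some $c>0$ and $\sigma\in\QQ$. Hence
$\vol(Y_\eps)=\eps^{-\sigma+o(1)}$, and $\sigma$ is the exponent of $\Sigma_0$.

We have shown that, for a rational number $\sigma$, the equality
$\max(\gamma(P),N)=\sigma$ holds if and only if
\[
\eps^{\sigma}\bx(Y_\eps)\ \text{ has a finite nonzero limit as }\eps\to0^+ .
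\]
For each $\sigma$ this is a first-order condition on the coefficients of $P$ in
the language of ordered fields, and it can be written down from $n,N,k$ and
$\sigma$. Quantifier elimination for real closed fields \cite{BPR} gives (ii).
For (iii), enumerate the rational numbers $\sigma$ and decide the condition for
each in turn. It holds for exactly one of them, so the procedure stops.
\end{proof}

\end{document}
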